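\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Rb}{\overline{\R^3}}
\newcommand{\e}{\epsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\theenumi}

\begin{document}

\title{Wild Cantor sets and a Thurston theorem for uniformly quasiregular maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

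\begin{abstract}
We determine when a quasiregular map of the $3$-sphere that behaves topologically like a hyperbolic map with a Cantor Julia set is conjugate to a uniformly quasiregular map. Counting the intersections of meridian disks with the handles of a defining sequence gives a critical exponent $Q$, and we prove that a conjugacy exists if and only if $Q<3$. For a wild Cantor Julia set, $Q$ is the infimum of the Hausdorff dimensions of its quasiconformal images. The same method gives a necessary and sufficient condition for a Semmes space, built from handlebodies of any genus, to be quasisymmetric to the $3$-sphere. In particular the space of Antoine's necklace with three links, a test case proposed by Pankka and Wu, is quasisymmetric to the sphere.
\end{abstract}

\maketitle

\section{Introduction}

In two dimensions there are good ways to recognize a conformal dynamical system from its topology. W.~Thurston's theorem \cite{DH} describes the post-critically finite branched covers of the sphere that are equivalent to rational maps. In the hyperbolic case, D.~Thurston \cite{Th} showed that this happens exactly when an energy attached to a map between graphs drops below one under iteration.

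In this paper we prove a theorem of this kind in $\Rb$, where the role of rational maps is played by the uniformly quasiregular (UQR) maps of Iwaniec and Martin \cite{IM}. It covers all hyperbolic maps whose Julia set is a Cantor set.

Such a Cantor set may be wild. Fletcher and Wu \cite{FW} realized an Antoine's necklace as a Julia set, Fletcher and Stoertz \cite{FS} realized a Cantor set of genus two, and Fletcher, Stoertz and Vellis \cite{FSV} realized Cantor sets of every genus. Each of these constructions starts from a handlebody in which many similar copies of itself have been arranged by hand. In the other direction, a hyperbolic Cantor Julia set is uniformly disconnected \cite{FV}, has finite genus, and takes each value of its local genus on a dense set \cite{FSV}. We refer to \cite{FV2} for a recent survey. These results do not decide whether a given topological model can be realized, and that is the question we answer.

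Our models are the \emph{topologically hyperbolic} maps of Definition \ref{def:th}. Briefly, these are quasiregular maps $f$ whose Julia set has a neighborhood $H$, made of handlebodies, over which an iterate $g$ of $f$ is an expanding covering, and outside which the iterates of $g$ have bounded dilatation. No bound is assumed for the iterates near the Julia set. Every hyperbolic UQR map with a Cantor Julia set is of this kind.

The sets $M_k=g^{-k}(H)$ are unions of handlebodies. Choose a random meridian disk for each handle of $H$, and let $x_a$ be the expected number of times these disks cross the handle $a$ of $M_k$. Set
\[ E_p(k)=\inf \sum_a x_a^p, \qquad Q(f)=\inf\{p>1 : E_p(k)<1 \text{ for some } k\}\in[1,\infty], \]
where the first infimum is over all ways of choosing the random disks. These numbers depend only on the topology. Our first main result is the following.

\begin{theorem}\label{thm:1}
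Let $f:\Rb\to\Rb$ be topologically hyperbolic. The following are equivalent.
\begin{enumerate}
\item $f$ is topologically conjugate to a UQR map.
\item $E_3(k)<1$ for some $k\in\N$.
\item $Q(f)<3$.
\end{enumerate}
\end{theorem}

Condition (ii) is verified by exhibiting finitely many disks. The Julia set is not required to be totally disconnected, only to have a neighborhood as above.

The exponent $Q(f)$ also has a geometric meaning.

\begin{theorem}\label{thm:2}
Let $f:\Rb\to\Rb$ be a hyperbolic UQR map whose Julia set is a wild Cantor set. Then
\[ \inf\{\dim_H \phi(J(f)) : \phi:\Rb\to\Rb \text{ is quasiconformal}\}=Q(f). \]
The infimum is the same if $\phi$ ranges over all homeomorphisms that conjugate $f$ to a UQR map.
\end{theorem}

This should be compared with the work of Pilgrim and D.~Thurston \cite{PT}, who relate graph energies to the conformal dimension of connected Julia sets. In Theorem \ref{thm:2} the conformal dimension of $J(f)$ as a metric space is zero, and $Q(f)$ measures only how it is knotted in space.

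We next turn to quasisymmetric uniformization. By a theorem of Bonk and Kleiner \cite{BK}, an Ahlfors $2$-regular, linearly locally contractible $2$-sphere is quasisymmetric to the round one. Semmes \cite{Se}, using an argument of Freedman and Skora \cite{FSk}, showed that the analogous statement fails in dimension three; see also \cite{HW}. His example is a decomposition space in which all the handlebodies of a defining sequence are given the same shape. Pankka and Wu \cite{PW} studied such \emph{Semmes spaces} in general, and found one necessary and one sufficient condition for a quasisymmetric parametrization. We give a condition that is both. The terms are defined in Section \ref{sec:prelims}.

\begin{theorem}\label{thm:3}
Let $X$ be the Semmes space of a sequence $(M_k)$ of finite type. Then $X$ is quasisymmetric to $\Rb$ if and only if there exists $n\in\N$ such that $E_3(W,M_{k+n}\cap W)<1$ for every $k$ and every component $W$ of $M_k$.
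\end{theorem}

Pankka and Wu parametrized the space of Antoine's necklace with $m\geq 10$ links, and singled out $m=3$ as the test for the sharpness of their necessary condition. In that case the energy is $8/9$.

\begin{corollary}\label{cor:1}
Let $m\geq3$.
\begin{enumerate}
\item The Semmes space of Antoine's necklace with $m$ links is quasisymmetric to $\Rb$.
\item Let $f$ be a hyperbolic UQR map of degree $m$ for which, as in \cite{FW}, the preimages of a solid torus define an Antoine's necklace with $m$ links. Then the infimum of the Hausdorff dimensions of the quasiconformal images of this necklace is $\log m/\log(m/2)$.
\end{enumerate}
\end{corollary}

Our last result shows that the obstruction in Theorem \ref{thm:1} does occur, and that the genus does not detect it.

\begin{theorem}\label{thm:4}
There exists a topologically hyperbolic map of $\Rb$ whose Julia set is a Cantor set of genus one, and which is not topologically conjugate to any UQR map.
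\end{theorem}

The necessity of our conditions is a form of the length--volume argument of Freedman and Skora. The main work is in the sufficiency. We first show that the optimal random disks may be taken pairwise disjoint. We then make the handles of $H$ very long by inserting cylinders along these disks. In the cylinders, the handles of $M_k$ become parallel round tubes of radii comparable to $x_a$, and a small $3$-energy is what allows their cross-sections to fit. All the knotting is confined to the remaining region, where the tubes can be as thin as we like. Finally, a small correction at each level keeps the distortion from accumulating.

Two questions are left open. We do not treat Julia sets without handlebody neighborhoods, such as those that separate space. We also do not know whether $Q(f)$ is determined by the ambient homeomorphism type of $J(f)$ alone.

\medskip

Section \ref{sec:prelims} contains the definitions. Disjoint disks are produced in Section \ref{sec:disjoint}, and the main construction is carried out in Section \ref{sec:construction}, with one technical lemma deferred to Appendix \ref{ap:straight}. Section \ref{sec:necessary} bounds the energy by volume. Theorems \ref{thm:1} and \ref{thm:2} are proved in Section \ref{sec:julia}, Theorem \ref{thm:3} in Section \ref{sec:semmes}, and Corollary \ref{cor:1} and Theorem \ref{thm:4} in Section \ref{sec:necklaces}.

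\section{Preliminaries}\label{sec:prelims}

All graphs, surfaces and handlebodies below are tame. We use without comment that in dimension three such objects can be made PL or smooth, and put in general position, by small isotopies \cite{Mo}.

\subsection{Uniformly quasiregular mappings}

We refer to \cite{Ri} for quasiregular maps. A non-constant quasiregular map is discrete and open, is differentiable almost everywhere with invertible derivative, and preserves null sets in both directions. A uniform limit of $K$-quasiregular maps is $K$-quasiregular. A family of $K$-quasiregular maps that omit a common open set is normal \cite{Mi}.

A map $f:\Rb\to\Rb$ is UQR if all of its iterates are $K$-quasiregular for a single $K$. The Julia set $J(f)$ consists of the points at which the iterates are not equicontinuous. A UQR map is \emph{hyperbolic} if $J(f)$ misses the \emph{post-branch set}, that is, the closure of the forward orbit of the branch set $\mathcal{B}(f)$.

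We will use the following relative approximation theorem.

\begin{theorem}[\cite{TV}]\label{thm:TV}
Let $\theta:U\to V$ be a homeomorphism between open subsets of $\R^3$ which is locally quasiconformal near a closed subset $C$ of $U$. Then $\theta$ can be approximated arbitrarily closely by locally quasiconformal homeomorphisms $U\to V$ that agree with $\theta$ on $C$. The same holds with bi-Lipschitz in place of quasiconformal.
\end{theorem}

\subsection{Handlebodies and energy}

A \emph{marked body} is a finite union $H\subset\R^3$ of disjoint handlebodies, together with a graph $\Gamma$ of which $H$ is a regular neighborhood. We call $\Gamma$ the \emph{spine}, and require its vertices to have valence $1$, $2$ or $3$. Each edge $e$ of $\Gamma$ runs through a handle $D_e\times[0,1]$ of $H$. A finite covering space of $H$ is marked by the preimage of $\Gamma$.

A \emph{pattern} is a pair $(H,P)$ of marked bodies with $P\subset\inte H$. Let $\Gamma'$ be the spine of $P$. A \emph{meridian of type $e$} is a properly embedded disk $D\subset H$ whose boundary is a core circle of the annulus $\partial D_e\times[0,1]$, and which meets $\Gamma'$ transversally, away from the vertices. For an edge $a$ of $\Gamma'$ let $n_a(D)$ be the number of points of $D\cap a$, and let $n(D)=(n_a(D))_a$.

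\begin{definition}\label{def:energy}
Let $\mathcal{C}_e$ be the convex hull of the vectors $n(D)$, where $D$ is a meridian of type $e$, and let $\mathcal{C}=\sum_e\mathcal{C}_e$. For $p>1$, the \emph{$p$-energy} of the pattern is
\[ E_p(H,P)=\inf\Big\{\sum_a x_a^p : x\in\mathcal{C}\Big\}. \]
\end{definition}

The energy is unchanged by homeomorphisms of the pattern, by isotopies of $P$ in $H$, and by the removal from $H$ of a boundary collar that misses $P$. If $E_p<1$, then $E_q\leq E_p$ for $q\geq p$, and $E_q<1$ for all $q$ close to $p$.

\subsection{Topologically hyperbolic maps}

\begin{definition}\label{def:th}
A non-constant quasiregular map $f:\Rb\to\Rb$ is \emph{topologically hyperbolic} if, after a M\"obius change of coordinates, there are an iterate $g=f^N$ and a non-empty marked body $H$ such that
\begin{enumerate}
\item[(H1)] $g^{-1}(H)\subset\inte H$ and $H\cap g(\mathcal{B}(g))=\emptyset$;
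\item[(H2)] the iterates of $g$ have uniformly bounded dilatation on $\Rb\setminus H$;
\item[(H3)] $H$ has a finite cover by connected, relatively open sets $U$ for which the diameters of the components of $g^{-k}(U)$ tend uniformly to $0$.
\end{enumerate}
We mark $M_k=g^{-k}(H)$ using the covering $g^k$, and set $E_p(k)=E_p(H,M_k)$.
\end{definition}

We regard $N$ and $H$ as part of the data. By Theorems \ref{thm:1} and \ref{thm:2}, the choice affects neither the condition $Q(f)<3$ nor the value in Theorem \ref{thm:2}.

\begin{remark}
Condition (H2) is often a matter of normalization. Suppose $f$ is a PL branched cover satisfying (H1) with $N=1$, and that $f$ maps $\Rb\setminus H$ into a PL ball $B$ disjoint from $H$. Take a cube $B'$ outside $H$ on which $f$ is injective. After post-composition with a PL homeomorphism that is supported outside $H$ and carries $B$ into $B'$, we may assume that $f|B'$ is a contracting similarity of $B'$. Then (H2) holds, and $f$ is unchanged on $M_1$.
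\end{remark}

\begin{lemma}\label{lem:th}
If $f$ is topologically hyperbolic, then $J(f)=\bigcap_kM_k$, and this set is completely invariant and disjoint from the post-branch set. Every hyperbolic UQR map with a Cantor Julia set is topologically hyperbolic.
\end{lemma}

\begin{proof}
The set $J(f)=J(g)$ is completely invariant because $f$ is continuous and open. Near a point outside $\bigcap_k M_k$, the iterates of $g$ have bounded dilatation and eventually omit $H$, so they form a normal family. At a point of $\bigcap_k M_k$ they are not equicontinuous, by (H3). The $g$-orbit of $\mathcal{B}(g)$ stays outside $M_1$. Its closure therefore misses $J(f)$, and so do the images of this closure under $f,\dots,f^{N-1}$.

Now let $f$ be a hyperbolic UQR map. Choose $r>0$ so that no ball $B(x,2r)$ with $x\in J(f)$ meets the post-branch set or contains $J(f)$. The inverse branches of the iterates on such a ball are uniformly quasiconformal and omit the post-branch set, so they form a normal family. Every limit as the order of the iterate tends to infinity is constant, since an open set meeting $J(f)$ covers $J(f)$ under all large iterates \cite{HMM}. Hence the preimages of the balls $B(x,r)$ shrink. If $J(f)$ is a Cantor set, it has a handlebody neighborhood $H$ inside the union of finitely many of these balls \cite{Ar}, and (H1)--(H3) hold for large $N$.
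\end{proof}

\subsection{Marked sequences and Semmes spaces}

Fix a marked body $H$. A \emph{rule} is a pattern $(H',P)$, where $H'$ is a component of $H$, together with a map $g:P\to H$ that sends each component of $P$ onto a component of $H$ as a covering. We require that $g$ pulls back the spine of $H$ to that of $P$, and that it extends to a sense-preserving, locally quasiconformal map near $P$.

\begin{definition}
A \emph{marked sequence} is a sequence of marked bodies $M_0\supset M_1\supset\cdots$ with maps $\pi_k:M_k\to H$, obtained from finitely many rules as follows. The map $\pi_0$ identifies each component of $M_0$ with a component of $H$, by a sense-preserving map that is bi-Lipschitz on a neighborhood. For each component $W$ of $M_k$ there is a rule with $H'=\pi_k(W)$ such that
\[ M_{k+1}\cap W=W\cap\pi_k^{-1}(P), \qquad \pi_{k+1}=g\circ\pi_k \quad\text{on } M_{k+1}\cap W. \]
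The sequence has \emph{finite type} if all the data are PL and each $g$ is injective on every component of $P$.
\end{definition}

A topologically hyperbolic map gives a marked sequence with $\pi_k=g^k$.

Suppose that $(M_k)$ has finite type, and fix $\lambda\in(0,1)$. Give $\Rb\setminus\bigcap_kM_k$ the length metric that is spherical outside $M_0$, and on $M_k\setminus M_{k+1}$ is $\lambda^k$ times the pull-back of the Euclidean metric by $\pi_k$. The completion $X$ is the \emph{Semmes space}. Topologically, it is $\Rb$ with each component of $\bigcap_kM_k$ collapsed to a point. This is the construction of \cite{Se,PW}, except that we add the point at infinity and define the charts on whole handlebodies.

\section{Disjoint meridians}\label{sec:disjoint}

The disks in Definition \ref{def:energy} may cross one another. In this section we show that nothing is lost by taking them disjoint.

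A \emph{system} for a pattern $(H,P)$ is a finite family of pairwise disjoint meridians $D_i$ with masses $m_i>0$, such that the masses of each type add up to $1$. It is a \emph{$(p,c)$-system} if there are numbers $\ell_a>0$ with
\begin{equation}\label{eq:system}
\sum_i m_i\,n_a(D_i)\leq \ell_a \quad\text{for all } a, \qquad \sum_a n_a(D_i)\,\ell_a^{p-1}\leq c\quad\text{for all } i.
\end{equation}
A $(p,c)$-system lifts to a $(p,c)$-system on any finite cover of $H$. Moreover, $(p,c)$-systems on the components of $H$ combine to give one on $H$.

The next proof combines convexity with the exchange argument from the theory of least area disks \cite{MY}.

\begin{lemma}\label{lem:disjoint}
If $E_p(H,P)<c$, then $(H,P)$ has a $(p,c)$-system.
\end{lemma}

\begin{proof}
Choose $x^0\in\mathcal{C}$ and $\delta>0$ so that the convex function $F(x)=\sum_a(x_a+\delta)^p$ satisfies $F(x^0)<c$. To a system we associate the vector $x=\sum_im_in(D_i)$. Fix one system, with value $F_0$ of $F$, and choose $B\geq F_0\delta^{1-p}$ so that each of its disks meets $\Gamma'$ at most $B$ times.

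Consider all systems whose disks each meet $\Gamma'$ at most $B$ times. Only finitely many vectors $n(D_i)$ occur, so the associated vectors $x$ form a finite union of polytopes. Fix a system that minimizes $F$ among them. Set $\ell_a=x_a+\delta$, and define the weight of a surface $S$ by
\[ w(S)=\sum_a\#(S\cap a)\,\ell_a^{p-1}. \]
Thus $\nabla F(x)\cdot n(D)=p\,w(D)$. Since mass can be shifted between disks of the same type, all disks of type $e$ in the system have the same weight $w_e$, and
\begin{equation}\label{eq:we}
\sum_ew_e=\sum_ax_a\ell_a^{p-1}\leq F(x)\leq F_0.
\end{equation}

{\bf Claim:} Every meridian $D$ of type $e$ has $w(D)\geq w_e$.

Suppose first that $D$ is disjoint from the system. If $w(D)<w_e$, then $D$ meets $\Gamma'$ at most $F_0\delta^{1-p}\leq B$ times. Shifting a little mass to $D$ would then decrease $F$, which is impossible.

In general, suppose that $w(D)<w_e$. We may arrange that $D$ meets the system transversally, in circles that miss $\Gamma'$. Among all such counterexamples take one with the fewest circles; there is at least one circle. Each circle $\gamma$ bounds a disk $\Delta(\gamma)$ in $D$ and a disk $\Delta'(\gamma)$ in the system. Choose $\gamma$ to minimize $w(\Delta(\gamma))$. We may take it innermost on $D$. Say $\gamma\subset D_i$.

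The disk $(D_i\setminus\Delta'(\gamma))\cup\Delta(\gamma)$ can be pushed off the system. By the first case its weight is at least $w(D_i)$, and so $w(\Delta'(\gamma))\leq w(\Delta(\gamma))$. Now let $\gamma_1\subset\Delta'(\gamma)$ be a circle that is innermost on $D_i$. Then
\[ w(\Delta'(\gamma_1))\leq w(\Delta'(\gamma))\leq w(\Delta(\gamma))\leq w(\Delta(\gamma_1)). \]
Hence $(D\setminus\Delta(\gamma_1))\cup\Delta'(\gamma_1)$ is an embedded disk of weight at most $w(D)$. After a small push it meets the system in fewer circles. This contradiction proves the claim.

By the claim, $\nabla F(x)\cdot(x^0-x)\geq0$. Convexity gives $F(x)\leq F(x^0)<c$, and \eqref{eq:system} follows from \eqref{eq:we}.
\end{proof}

\begin{lemma}\label{lem:compose}
Let $(H,P)$ and $(P,R)$ be patterns. If $(P,R)$ has a $(p,c)$-system, then $E_p(H,R)\leq c\,E_p(H,P)$.
\end{lemma}

\begin{proof}
Let $a$ and $b$ range over the edges of the spines of $P$ and $R$ respectively. Let $y_{ab}$ be the sum of $m_in_b(D_i)$ over the disks of type $a$ in the system. By \eqref{eq:system}, $\sum_ay_{ab}\leq\ell_b$ and $\sum_by_{ab}\ell_b^{p-1}\leq c$.

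A meridian $D$ for $(H,P)$ can be isotoped to meet $P$ in $n_a(D)$ cross-sections of the handle $a$, for each $a$. Choose one disk of each type from the system, at random according to the masses, and replace these cross-sections by parallel copies of the chosen disks. The result is a meridian for $(H,R)$ whose expected number of intersections with $b$ is $\sum_an_a(D)y_{ab}$. Thus if $x$ is admissible in the definition of $E_p(H,P)$, then $z_b=\sum_ax_ay_{ab}$ is admissible for $E_p(H,R)$. By H\"older's inequality,
\[ \sum_bz_b^p\leq\sum_b\ell_b^{p-1}\sum_ax_a^p\,y_{ab}\leq c\sum_ax_a^p. \qedhere \]
\end{proof}

For a topologically hyperbolic map, $(M_k,M_{k+l})$ is a cover of $(H,M_l)$. The two lemmas therefore give
\begin{equation}\label{eq:submult}
E_p(k+l)\leq E_p(k)\,E_p(l).
\end{equation}

\section{Construction of a geometric model}\label{sec:construction}

In this section we show that a marked sequence of small energy can be re-embedded with bounded distortion at all levels. The letter $C$ denotes absolute constants.

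\subsection{Flat handlebodies}

Let $H$ be a marked body with spine $\Gamma$, and let $A\geq100$ be an integer. For each vertex take segments of length $A/2$ from the origin along distinct positive coordinate axes, one for each half-edge. Take the $5$-neighborhood of these segments, cut off perpendicularly at the far ends. Glue the end disks in pairs by isometries, respecting orientation, as prescribed by $\Gamma$.

The result is a flat oriented manifold that contains $\Gamma$ as a graph with straight edges of length $A$. For $t\leq5$, let $N_t=N_t(A)$ be the closed $t$-neighborhood of $\Gamma$ in it. We identify $H$ with $N_4(100)$, preserving the spine, the handles and the orientation, and we identify $H$ together with a thin outer collar with $N_5(100)$. If $H$ is PL this can be done by a bi-Lipschitz map. Stretching the handles then identifies $H$ with $N_4(A)$. We call this a \emph{flat structure of length $A$} on $H$. It pulls back to a flat structure on any finite cover.

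A smooth sense-preserving local diffeomorphism $\Phi$ between flat manifolds is \emph{$(\alpha,\beta)$-straight} if at every point
\[ \dist(D\Phi,CO)\leq\alpha|D\Phi| \qquad\text{and}\qquad |D^2\Phi|\leq\beta|D\Phi|. \]
Here $CO$ is the set of positive multiples of rotations. The second inequality says in particular that $\log|D\Phi|$ is locally $\beta$-Lipschitz.

\subsection{A nearly conformal pattern}

Let $(H,P)$ be a pattern. Give both bodies flat structures of length $A$, so that $H=N_4$ and $P=N_4'$.

\begin{proposition}\label{prop:thin}
Let $1<p\leq3$, $0<\e\leq10^{-4}$ and $0<\beta<1$. Suppose $(H,P)$ has a $(p,\e)$-system. Then for all large $A$, the inclusion of $N_5'$ in $\inte H$ is isotopic to a smooth embedding $\Psi:N_5'\to N_1$ such that
\begin{enumerate}
\item $\Psi$ is $(\beta,\beta)$-straight;
\item $|D\Psi|\leq C\sqrt{\e}$;
\item for each $y\in\Gamma$, the integral of $|D\Psi|^p$ over $\Gamma'\cap\Psi^{-1}(B(y,2))$ with respect to arc length is at most $C\e$.
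\end{enumerate}
Moreover, for any marked body and all large $A$, the inclusion of $N_5$ in $\R^3$ is isotopic to a $(\beta,\beta)$-straight embedding.
\end{proposition}

\begin{proof}
Let $D_i$, $m_i$ and $\ell_a$ be as in \eqref{eq:system}. If the edge $a$ meets some $D_i$, then $\ell_a\leq1$. Since $p\leq 3$, it follows that
\begin{equation}\label{eq:area}
\sum_an_a(D_i)\,\ell_a^2\leq\e \quad\text{for all } i.
\end{equation}

\emph{Step 1: a framed graph.} We begin with $A=100$. The $D_i$ are disjoint and handlebodies are irreducible. So an isotopy carries the $D_i$ to flat cross-sections of the handles, at distance at least $10$ from the vertices. A further isotopy, which maps each of these cross-sections into itself, moves $N_5'$ into the interior of $N_1$.

To each point of $D_i\cap a$ assign a round disk of radius $11\ell_a$. For fixed $i$, these disks can be placed disjointly inside the unit disk $D_i\cap N_1$. To see this, enclose each in a square whose side is the least power of $2$ that is at least $22\ell_a$. By \eqref{eq:area} the squares have total area at most $44^2\e<1$. They can therefore be placed in a unit square as dyadic subsquares, in order of decreasing size.

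After further isotopies we may assume the following. The embedding of $N_5'$ is smooth, and is a similarity near each vertex. The graph $\Gamma'$ crosses each $D_i$ along straight segments, parallel to the axis of the handle, through the centers of the assigned disks. Each edge $a$ contains one more straight segment $I_a$, away from the vertices and the $D_i$.

Parametrize the image of an edge by arc length as $\gamma(u)$. Orthonormalizing the derivative of the embedding gives a frame $F(u)\in SO(3)$ whose first vector is $\gamma'(u)$. By a homotopy, make $F$ constant on the straight segments just described. By the uniqueness of tubular neighborhoods, this framed graph determines the isotopy class of the embedding.

\emph{Step 2: long handles.} Cut $H$ along each $D_i$ and insert a round cylinder of length $m_i(A-100)$. The masses of each type add up to $1$, so this produces $N_4(A)$. Extend $\gamma$ across the cylinders by straight segments, which we call \emph{strands}, and extend $F$ as a constant along them. The part of the framed graph outside the strands does not depend on $A$.

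\emph{Step 3: the speed.} Let $\beta'$ be a small absolute multiple of $\beta$, and let $r<\min_a\ell_a$ be a small positive number independent of $A$. We define a smooth positive function $v(u)$ on each edge $a$. Outside the strands, set $v=r$ for the moment. On each strand, let $v$ rise from $r$ to $2\ell_a$ along the first $C/\beta'$ units of length, stay constant, and return to $r$ along the last $C/\beta'$ units, with $|v'|,|v''|\leq\beta'$. By \eqref{eq:system},
\[ \int\frac{du}{v(u)}\leq T+\sum_i n_a(D_i)\frac{m_iA}{2\ell_a}\leq T+\frac A2, \]
where $T$ does not depend on $A$. Suppose that $A\geq2T$.

On $I_a$ replace $v$ by $r(1-\tau b)$, where $b$ is a fixed smooth bump function with maximum $1$, and $0\leq\tau<1$. The integral tends to infinity as $\tau\to1$, so we may choose $\tau$ to make it equal to $A$. On $I_a$, both $|v'|$ and $|v''|$ are $O(r)$, uniformly in $\tau$.

\emph{Step 4: the embedding.} Use coordinates $(s,z)$ on the tube around $a$ in $N_5'(A)$, where $0\leq s\leq A$, $z\in\R^2$ and $|z|\leq5$. Let $u(s)$ solve $du/ds=v(u)$ with $u(0)=0$, and set
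\[ \Psi(s,z)=\gamma(u(s))+L(s)(0,z), \qquad L(s)=v(u(s))F(u(s)). \]
Near a vertex, these formulas are all given by one similarity of ratio $r$, and we use that similarity on the rest of $N_5'$.

The image consists of tubes of radius $5v$. This radius is at most $5r$ outside the cylinders and at most $10\ell_a$ inside them. So for small $r$ the map $\Psi$ is an embedding into $N_1$. It has the framed graph of Step 2, and so lies in the required isotopy class.

The frame $F$ is constant wherever $v>r$. Hence the first two derivatives of $L(s)$ have norm at most $C(\beta'+O(r))v$. Since the derivative of $\gamma(u(s))$ is the first column of $L(s)$, we get the same bound for $|D\Psi-L|$ and $|D^2\Psi|$. This proves (i). For small $r$, part (ii) follows from \eqref{eq:area}.

On $\Gamma'$ we have $|D\Psi|^p\,ds=v^{p-1}\,du$. The part outside the strands contributes $O(r^{p-1})$ in total, which is less than $\e$ for small $r$. In each cross-section of a cylinder, the sum of $v^{p-1}$ over the strands is at most $4\e$ by \eqref{eq:system}. This proves (iii).

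For the last assertion, carry out the same construction in $\R^3$ with no disks and no strands.
\end{proof}

\subsection{Passing to the limit}

If we simply composed the embeddings $\Psi$, their small errors would accumulate. The following lemma prevents this. Its proof is given in Appendix \ref{ap:straight}.

\begin{lemma}\label{lem:straight}
There are absolute constants $\eta,\beta_0\in(0,\frac1{100})$ and $A_1$ with the following property. Let $A\geq A_1$, and let $\Theta:N_4(A)\to\R^3$ be $(3\eta,\beta_0)$-straight. Then there is a diffeomorphism $\sigma$ of $N_4$, equal to the identity outside $N_3$, such that $\dist(\sigma(x),x)\leq\frac1{10}$, $|D\sigma-I|\leq\frac1{10}$, and $\Theta\circ\sigma$ is $(\eta,\eta)$-straight on $N_1$.
\end{lemma}

\begin{proposition}\label{prop:limit}
There is an absolute constant $\e_1>0$ with the following property. Let $1<p\leq3$, and let $(M_k)$ be a marked sequence over a PL body $H$, all of whose rules have $p$-energy less than $\e_1$. Then there are a constant $K$ and quasiconformal maps $h_k:\Rb\to\Rb$, converging uniformly to a map $h$, such that
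\begin{enumerate}
\item $h_{k+1}=h_k$ outside $M_k$;
\item for almost every $x\in M_0$, the linear map $Dh_k(x)D\pi_i(x)^{-1}$ has dilatation at most $K$, where $i$ is the largest index with $i\leq k$ and $x\in M_i$;
\item if $x\neq y$ and $h(x)=h(y)$, then for each $k$ the points $x$ and $y$ are joined in $M_k$ by a path whose image under $\pi_k$ has length at most $K$;
\item $h(\bigcap_kM_k)$ has zero $p$-dimensional Hausdorff measure.
\end{enumerate}
\end{proposition}

\begin{proof}
Give $H$ a flat structure of length $A$, and pull it back to the bodies $P$ in the rules and to each $M_k$. In this proof, derivatives refer to these structures. Let $d_k$ be the flat path metric on $M_k$, let $\Gamma_k$ be its spine, and call the $1$-neighborhood of $\Gamma_k$ its \emph{core}.

Let $\beta=\min\{\eta,\beta_0/4\}$. By Lemma \ref{lem:disjoint}, each rule has a $(p,\e_1)$-system. Choose $A\geq A_1$ so large that Proposition \ref{prop:thin} applies to all the rules and to $M_0$. By isotopy extension and Theorem \ref{thm:TV}, for each rule there is a quasiconformal map $\theta:H'\to H'$ that equals $\Psi$ on $P$, is the identity near $\partial H'$, and is homotopic to the identity relative to $\partial H'$. These maps lift to a homeomorphism $\theta_k$ of $M_k$, which we extend by the identity. On $M_{k+1}$, the map $\theta_k$ is locally a copy of some $\Psi$, and it takes values in the core of $M_k$. In the same way, there is a bi-Lipschitz map $h_0$ of $\Rb$ that is the identity near $\infty$ and is $(\beta,\beta)$-straight on $M_0$.

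Suppose that $h_k$ has been defined and is $(\eta,\eta)$-straight on the core of $M_k$. On $M_{k+1}$, the map $\Theta=h_k\circ\theta_k$ satisfies $\dist(D\Theta,CO)\leq3\eta|D\Theta|$ and
\[ |D^2\Theta|\leq\eta|Dh_k||D\theta_k|^2+\beta|Dh_k||D\theta_k|\leq2(C\sqrt{\e_1}+\beta)|D\Theta|. \]
So $\Theta$ is $(3\eta,\beta_0)$-straight if $\e_1$ is small. Let $\sigma_{k+1}$ be the diffeomorphism of $M_{k+1}$ given by Lemma \ref{lem:straight}, extended by the identity, and set
\[ \tau_k=\theta_k\circ\sigma_{k+1},\qquad h_{k+1}=h_k\circ\tau_k. \]
Then $h_{k+1}$ is $(\eta,\eta)$-straight on the core of $M_{k+1}$, and the induction continues. On all of $M_k$, the dilatation of $h_k$ is at most $C$, and $|Dh_k|$ varies by at most a factor $C$ on any ball of radius $5$.

Property (i) is clear. For $i<k$ we have $h_k=h_i\circ\theta_i$ on $M_i\setminus M_{i+1}$. There are finitely many maps $\theta$, and the flat and Euclidean structures on $H$ are bi-Lipschitz equivalent. This gives (ii).

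There is a constant $b$ such that each $\tau_k$ moves points of $M_k$ by at most $b$ in the metric $d_k$. If $\e_1$ is small, then $\tau_k:(M_{k+1},d_{k+1})\to(M_k,d_k)$ is $\frac12$-Lipschitz. Therefore $\tau_k\circ\cdots\circ\tau_{j}$ and $\tau_k\circ\cdots\circ\tau_{j-1}$ differ by at most $2^{k-j}b$. As $j\to\infty$ they converge uniformly to a map $t_k$, which is the identity outside $M_k$ and moves points within $M_k$ by at most $2b$. So $h_j$ converges uniformly to a map $h$, and $h=h_k\circ t_k$ for every $k$. If $x\neq y$ and $h(x)=h(y)$, then $t_k(x)=t_k(y)$. Hence $x,y\in M_k$ and $d_k(x,y)\leq4b$, which proves (iii).

Finally, let $Y_k$ be the set of points of $\Gamma_k$ at integer distance from the vertices. The quantities
\[ I_k=\int_{\Gamma_k}|Dh_k|^p\,ds \qquad\text{and}\qquad \sum_{y\in Y_k}|Dh_k(y)|^p \]
are comparable, with absolute constants. On $\Gamma_{k+1}$ we have $|Dh_{k+1}|\leq C\,(|Dh_k|\circ\theta_k)\,|D\theta_k|$, and the balls $B(y,2)$ with $y\in Y_k$ cover the core of $M_k$. So Proposition \ref{prop:thin}(iii) gives $I_{k+1}\leq C\e_1I_k\leq I_k/2$ for small $\e_1$. The set $h(M_k)\subset h_k(M_k)$ is covered by the images under $h_k$ of the balls $B(y,5)$ in $M_k$, and these images have diameter at most $C|Dh_k(y)|$. Since $I_k\to0$, this proves (iv).
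\end{proof}

\section{Bounding the energy by volume}\label{sec:necessary}

The converse statements all rest on the following lemma.

\begin{lemma}\label{lem:volume}
Let $(H,P)$ be a pattern with $\partial H$ smooth. Suppose that $P$ is marked by a map $\pi$ that sends each of its components, as a covering, onto a component of a marked body $H_0$. Suppose also that the local inverses of $\pi$ are $K$-quasiconformal on an open set $O\subset\inte H_0$ that contains a polygonal graph isotopic in $H_0$ to the spine. Then
\[ E_3(H,P)\leq C\vol(P) \qquad\text{and}\qquad E_p(H,P)\leq C\sum_W\deg(\pi|W)(\diam W)^p \]
for $1<p\leq3$. Here $W$ runs over the components of $P$, and $C$ depends only on $H$, $H_0$, $O$ and $K$.
\end{lemma}

\begin{proof}
Let $\Gamma_0\subset O$ be the polygonal graph, and fix a small $\rho>0$. For $|v|<\rho$, the graph $\pi^{-1}(\Gamma_0+v)$ is isotopic in $P$ to the spine $\Gamma'$. Denote by $a_v$ its edge corresponding to $a$. It is a union of arcs $\phi(I+v)$, where $I$ is a segment of $\Gamma_0$ and $\phi$ is a branch of $\pi^{-1}$ on the $\rho$-neighborhood $U_I$ of $I$. Let $U_a$ be the union of the corresponding sets $\phi(U_I)$. The sets $U_a$ have bounded overlap. By Fubini's theorem, H\"older's inequality and the inequality $|D\phi|^3\leq K|J_\phi|$,
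\begin{equation}\label{eq:length}
\int_{|v|<\rho}\operatorname{length}(a_v)\,dv\leq C\vol(U_a)^{1/3}.
\end{equation}

Take the handles $D_e\times[0,1]$ of $H$ to be smooth. For almost every $v$, each $\phi$ is absolutely continuous on $I+v$, and is differentiable with invertible derivative at almost every point of $I+v$. For such $v$ and almost every $t$, the disk $D_e\times\{t\}$ meets $a_v$ in finitely many points. Each of them is the image of such a point of differentiability, and the tangent to $a_v$ there is transverse to the disk. By the area formula, the average over $t$ of the number of these points is at most $C\operatorname{length}(a_v)$.

We check that these intersections can be made topologically transverse. After rescaling about one of them, $\phi$ is as close as we wish to its linearization on $B(0,3)$. By the deformation theorem of Edwards and Kirby \cite{EK}, a small isotopy supported in $B(0,2)$ makes $\phi$ equal to the linearization on $B(0,1)$. As the isotopy is small, it creates no new intersections. Hence the intersection numbers above form a vector $n(D)$ for some meridian $D$ of type $e$.

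Averaging over $t$ and $v$ and summing over $e$, we obtain from \eqref{eq:length} a vector $x$ in the closure of $\mathcal{C}$ with $x_a\leq C\vol(U_a)^{1/3}$. Both estimates follow.
\end{proof}

\section{Energy and Julia sets}\label{sec:julia}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Conditions (ii) and (iii) are equivalent by the remarks after Definition \ref{def:energy}.

Assume (i). The energies and the conditions (H1) and (H3) are invariant under conjugacy, so we may suppose that $f$ itself is UQR. Remove a thin collar from $H$ so that its boundary becomes smooth, and apply Lemma \ref{lem:volume} with $\pi=g^k$. This gives $E_3(k)\leq C\vol(M_k)$, with $C$ independent of $k$. It remains to see that $J(f)$ has measure zero.

The set $J(f)$ has empty interior, since on its interior the iterates would omit $\Rb\setminus H$. Fix a small $r>0$. By compactness, each ball $B(y,r)$ with $y\in J(f)$ contains a ball of a fixed radius that misses $J(f)$. Given $x\in J(f)$, pull these two balls back from $y=g^k(x)$ to $x$. The inverse branches are uniformly quasisymmetric on $B(y,r)$ \cite[Theorem 11.14]{He}, and their images shrink. So $x$ is not a density point of $J(f)$. Hence $E_3(k)\to0$, and (ii) holds.

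Now assume (ii). We may take $H$ to be PL. By \eqref{eq:submult}, after replacing $g$ by an iterate we have $E_3(1)<\e_1$. Let $h_k$ and $h$ be given by Proposition \ref{prop:limit}. A path of bounded length in $H$ splits into a bounded number of subpaths, each lying in one of the sets $U$ of (H3). So Proposition \ref{prop:limit}(iii) shows that $h$ is injective. Thus $h$ is a homeomorphism, and $h_k^{-1}\to h^{-1}$ uniformly. We claim that $F=h\circ f\circ h^{-1}$ is UQR.

Let $\nu(x)=\sup\{i: x\in M_i\}$, with $\nu(x)=0$ for $x\notin H$. After enlarging $K$, for almost every $x\in\Rb$ the map
\begin{equation}\label{eq:dil}
Dh_k(x)\,Dg^{i}(x)^{-1}, \qquad i=\min\{\nu(x),k\},
\end{equation}
has dilatation at most $K$.

Fix $j$, and consider the quasiregular map $h_k\circ g^j\circ h_{k+j}^{-1}$ at the point $h_{k+j}(x)$. If $\nu(x)\geq j$, then $\nu(g^j(x))=\nu(x)-j$. In this case the derivative is the product of one map of the form \eqref{eq:dil} and the inverse of another. If $\nu(x)=i<j$, there is an additional middle factor $Dg^{j-i}(g^i(x))$. Since $g^i(x)\notin M_1$, this factor has bounded dilatation by (H2). Letting $k\to\infty$, we see that the iterates $F^{Nj}$ are quasiregular with a common bound on their dilatations.

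It remains to show that $F$ is quasiregular. Since $J(f)$ is completely invariant, there is $c$ such that $f(M_c)$ and $f^{-1}(M_c)$ lie in $H$. As $f$ commutes with $g$, we get $\nu(x)-c\leq\nu(f(x))\leq\nu(x)+c$. So the middle factor in the derivative of $h_k\circ f\circ h_k^{-1}$ is the derivative of an iterate of $f$ of order at most $Nc+1$, or the inverse of one. Letting $k\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
By Theorem \ref{thm:1} we have $Q(f)<3$. Let $Q(f)<p\leq3$, and repeat the construction above with an iterate for which $E_p(1)<\e_1$. Since $f$ is UQR, \eqref{eq:dil} shows that the maps $h_k$ are uniformly quasiconformal. Hence $h$ is quasiconformal, and $\dim_Hh(J(f))\leq p$ by Proposition \ref{prop:limit}(iv).

A quasiconformal conjugate of $f$ is UQR, and $Q(f)$ is invariant under conjugacy. So it remains to show that $Q(f)\leq p$ whenever $\dim_HJ(f)<p\leq3$. A wild Cantor set has dimension at least one (see \cite{FV2}), so $p>1$.

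For $x\in J(f)$, let $W_k(x)$ be the component of $M_k$ containing $x$. Since $J(f)$ is totally disconnected, the components of $M_k$ shrink uniformly. So there is $k_0$ such that, for $k\geq k_0$, the map $g^{k-k_0}$ sends each of them homeomorphically onto a component of $M_{k_0}$. In particular, the degree of $g^k$ on a component of $M_k$ is bounded. The inverses of these homeomorphisms are uniformly quasiconformal, and so are uniformly quasisymmetric on each component of $M_{k_0+1}$. It follows that
\[ \diam W_k(x)\leq C\dist(x,\partial W_{k+1}(x)) \qquad\text{for } k>k_0. \]
Given a small $r$, take the largest $k$ with $B(x,r)\subset W_k(x)$. Then $\diam W_k(x)\leq Cr$.

Since $J(f)$ has zero $p$-dimensional measure, it can therefore be covered by finitely many disjoint components $W_i$ of sets $M_{k_i}$, with $k_i\geq1$ and with $\sum_i(\diam W_i)^p$ as small as we like. Let $P$ be their union, with $\pi=g^{k_i}$ on $W_i$. By Lemma \ref{lem:volume} we may assume that $E_p(H,P)\leq\frac12$.

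For large $k$ we have $M_k\subset\inte P$, and $(W_i,M_k\cap W_i)$ is a cover of a component of $(H,M_{k-k_i})$. Lemmas \ref{lem:disjoint} and \ref{lem:compose} now give
\[ E_p(k)\leq\tfrac12\max_iE_p(k-k_i). \]
Hence $E_p(k)\to0$, and $Q(f)\leq p$.
\end{proof}

\section{Energy and Semmes spaces}\label{sec:semmes}

In this section, $\lesssim$ and $\simeq$ denote comparisons whose constants do not depend on the level, the point or the radius. If $W$ is a component of $M_k$, its \emph{children} are the components of $M_{k+1}\cap W$. In $X$, the set $W$ has diameter $\simeq\lambda^k$, and its children lie at distance $\gtrsim\lambda^k$ from its complement. The number of children is bounded, so $X$ is doubling.

\begin{proof}[Proof of Theorem \ref{thm:3}]
Suppose first that the energy condition holds. For fixed $n$ there are only finitely many patterns $(W,M_{k+n}\cap W)$, up to the identifications $\pi_k$. So their energies are bounded away from $1$. By Lemmas \ref{lem:disjoint} and \ref{lem:compose}, after replacing $n$ by a multiple they are all less than $\e_1$. The sequence $(M_{nk})_k$ has finite type, and with the parameter $\lambda^n$ it defines a bi-Lipschitz equivalent metric. We may therefore assume that $n=1$.

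Apply Proposition \ref{prop:limit}, choosing the maps $\theta$ to be bi-Lipschitz. For a component $W$ of $M_k$, let $r_W$ be the maximum of $|Dh_k|$ on $W$, computed in the flat structure. Then $r_W\lesssim2^{-k}$. The flat diameter of $W$ is bounded, so $|Dh_k|\simeq r_W$ on $W$. The construction gives the following.
\begin{enumerate}[(a)]
\item $\diam h(W)\lesssim r_W$.
\item If $W'$ is a child of $W$, then $r_{W'}\simeq r_W$, and $h(W')$ lies at distance $\gtrsim r_W$ from the complement of $h(W)$.
\item On $W\setminus M_{k+1}$, the map $h$ multiplies $X$-lengths by a factor $\simeq r_W\lambda^{-k}$.
\end{enumerate}
By (a) and Proposition \ref{prop:limit}(iii), $h$ induces a homeomorphism $X\to\Rb$.

Fix $x\in X$ and a small $r$, and choose $j$ with $\lambda^{j+1}<r\leq\lambda^j$. Let $L$ be the supremum of the distance from $h(x)$ to $h(y)$ over $d(x,y)\leq r$, and let $l$ be its infimum over $d(x,y)\geq r$. Since $X$ is compact, connected and doubling, it is enough to show that $L\lesssim l$ \cite[Theorem 10.19]{He}. Fix a large integer $c$.

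If $x\in M_{j+c}$, then $B(x,r)$ lies between the components of $M_{j+c}$ and $M_{j-c}$ that contain $x$, and (a) and (b) give $L\lesssim l$. Otherwise, $x\in W\setminus M_{k+1}$ for a component $W$ of some $M_k$ with $k<j+c$. (A point outside $M_0$ is treated in the same way, with $k=0$ and $r_W=1$.) Let $\rho=\min\{r,\lambda^{k+c}\}$. The estimate in (c) holds throughout $B(x,\rho)$, and so $l\gtrsim\rho\, r_W\lambda^{-k}$. If $\rho=r$, then (c) also gives $L\lesssim r\,r_W\lambda^{-k}\lesssim l$. If $\rho<r$, then $|j-k|\leq c$, and (a) and (b) give $L\lesssim r_W\lesssim l$. Thus $h$ is quasisymmetric.

Conversely, let $\phi:X\to\Rb$ be a quasisymmetric homeomorphism. We regard it as a map on $\Rb$, and assume that $\infty\notin\phi(M_0)$. In $X$, each set $W\setminus M_{k+1}$ contains a ball of radius $\simeq\diam W$. Its image contains a Euclidean ball of radius $\simeq\diam\phi(W)$. Hence there is $\kappa<1$ such that
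\begin{equation}\label{eq:vol}
\vol\phi(M_{k+n}\cap W)\leq\kappa^n\vol\phi(W).
\end{equation}

Fix an open collar $O$ of $\partial H$ in $H$ whose closure misses all the bodies $P$ in the rules. On the corresponding collar of $W$, the map $\phi$ is an embedding. The curves $\phi(\partial D_e)$ are null-homotopic in $\phi(W)$, so by Dehn's lemma they bound disjoint disks there. By Alexander's theorem, these disks cut $\phi(W)$ into balls. So the restriction of $\phi$ to the collar extends to a homeomorphism from $W$ onto $\phi(W)$.

Apply this to every component of $M_{k+n}\cap W$, and use $\phi$ on the rest of $W$. We obtain a homeomorphism from the pattern $(W,M_{k+n}\cap W)$ to the pattern $(\phi(W),\phi(M_{k+n}\cap W))$. The markings of the image have inverses that are uniformly quasiconformal on $O$. Moreover, $O$ contains a graph isotopic to the spine. Indeed, $H$ is the product of an interval with a surface that contains the spine, and this surface can be pushed into the collar.

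Suppose now that for each $n$ there is a component $W_n$ of some $M_{k_n}$ with $E_3(W_n,M_{k_n+n}\cap W_n)\geq1$. After passing to a subsequence, all $W_n$ are identified with the same component $H'$ of $H$. Normalize each $\phi(W_n)$ by a similarity, so that it has diameter $1$ and contains the origin. The resulting embeddings of $O\cap H'$ are uniformly quasisymmetric, and a subsequence converges uniformly to an embedding.

In the image of the limit, choose a smooth surface parallel to the boundary, and let $H''$ be the compact region it bounds. For large $n$, this surface lies in the collar of $\phi(W_n)$ and is parallel to its boundary, and the isotopy classes on it of the curves $\partial D_e$ do not depend on $n$. So Lemma \ref{lem:volume} applies with the fixed outer body $H''$. By \eqref{eq:vol}, the energies are at most $C\kappa^n$. This is a contradiction.
\end{proof}

\section{Necklaces}\label{sec:necklaces}

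We mark a solid torus by its core, regarded as a single edge. The \emph{geometric index} of a union of disjoint solid tori inside a solid torus is the least number of points in which a meridian meets their cores. An Antoine chain and a Whitehead double both have index $2$. The index is multiplicative: if $P$ has index $\mu$ in $T$, and $R$ has index $\mu'$ in each component of $P$, then $R$ has index $\mu\mu'$ in $T$. This goes back to Schubert \cite{Sc}; see \cite{AGRW,GRWZ} for links.

Suppose that $(M_k)$ consists of solid tori, and that each of them has $m$ children, with index $\mu$. For the pattern $(W,M_{k+n}\cap W)$, every $x\in\mathcal{C}$ has $m^n$ entries, and their sum is at least $\mu^n$. By H\"older's inequality,
\begin{equation}\label{eq:index}
E_p(W,M_{k+n}\cap W)\geq(\mu^pm^{1-p})^n.
\end{equation}
For $p=3$, this is the comparison of circulation with growth made in \cite{PW}.

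\begin{proof}[Proof of Corollary \ref{cor:1}]
For each link of an Antoine chain, there is a meridian that meets its core twice and misses the other cores. Giving these meridians equal mass shows that the $p$-energy of one step is at most $m(2/m)^p$. By Lemmas \ref{lem:disjoint} and \ref{lem:compose}, equality holds in \eqref{eq:index} with $\mu=2$. For $p=3$ and $n=1$ the value is $8/m^2<1$, so Theorem \ref{thm:3} gives (i). Since $2^pm^{1-p}<1$ exactly when $p>\log m/\log(m/2)$, Theorem \ref{thm:2} gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:4}]
We start from the genus one case of the construction in \cite[Sections 3 and 5]{FSV}. It provides a fixed unknotted solid torus $T$ in a ball $B_0$ and, for arbitrarily large $m$, a UQR map $f$ of degree $m$ with the following properties. The set $f^{-1}(T)$ is an Antoine chain $\phi_1(T)\cup\dots\cup\phi_m(T)$ in $T$, where the $\phi_i$ are branches of $f^{-1}$ and are similarities of ratio at most $C/m$. Moreover, $f$ maps the complement of $T$ into the complement of $B_0$.

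Identify $T$, by a bi-Lipschitz map, with the product of $\R/\Z$ and a very small disk. In this product metric, $T$ contains a Whitehead curve of length less than $2.05$. So there is a $2.1$-Lipschitz, sense-preserving smooth embedding $\psi$ of $T$ onto a thin tube around this curve, which we choose to preserve the zero framing. Both tori are unknotted, so $\psi$ extends to a bi-Lipschitz map of $\Rb$ supported in $B_0$.

Let $j=\lceil\frac23\log_2m\rceil$ and $\widetilde f=\psi^{-j}\circ f$. The inverse branches of $\widetilde f$ on $T$ are the maps $\phi_i\circ\psi^j$, so (H1) holds with $H=T$ and $N=1$. Outside $T$ the iterates of $\widetilde f$ agree with those of $f$, so (H2) holds. The inverse branches have Lipschitz constant at most
\[ C\,(2.1)^j/m\leq C'm^{-1/4}, \]
which is less than $1$ for large $m$. Then (H3) holds, and $J(\widetilde f)$ is a Cantor set defined by solid tori.

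Each stage has index $\mu=2^{j+1}$ in the previous one. In particular no $M_k$ lies in a union of disjoint balls in $T$, so $J(\widetilde f)$ has genus exactly one. Finally $\mu^3>m^2$, so \eqref{eq:index} gives $E_3(k)\geq1$ for all $k$. By Theorem \ref{thm:1}, $\widetilde f$ is not conjugate to a UQR map.
\end{proof}

\appendix

\section{A straightening lemma}\label{ap:straight}

The reason Lemma \ref{lem:straight} holds is that, along a curve, the derivative in the normal directions can be changed freely. The angles at the vertices cannot be changed in this way, so we first correct them by bending the edges over a long distance.

\begin{proof}[Proof of Lemma \ref{lem:straight}]
Let $S\geq100$ be a constant to be chosen, and set $A_1=4S$. Assume that $\beta_0\leq\eta/S$ and that $\eta S$ is small. Below, $C$ is independent of $S$, $\eta$ and $\beta_0$. Write $\omega=|D\Theta|$. This function varies by at most a factor $C$ on each ball of radius $2S$.

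\emph{Step 1: the vertices.} Use the flat chart centered at a vertex $v$. Choose $L_v\in CO$ with $|L_v-D\Theta(v)|\leq3\eta\,\omega(v)$. Let $\chi$ be a fixed smooth function that is supported in the unit ball and equals $1$ near the origin. Near each vertex set
\[ \Theta_1(x)=\Theta(x)+\chi(x/S)\,(L_v-D\Theta(v))x, \]
and set $\Theta_1=\Theta$ elsewhere. Then $D\Theta_1(v)=L_v$, and
\[ |\Theta_1-\Theta|\leq C\eta S\omega,\qquad |D\Theta_1-D\Theta|\leq C\eta\omega,\qquad |D^2\Theta_1|\leq C\eta\omega/S. \]

\emph{Step 2: the edges.} Along an edge, use coordinates in which its direction is $e_1$. For a matrix $M$ near $CO$, let $G(M)\in CO$ be $|Me_1|$ times the Gram--Schmidt orthonormalization of $M$. The map $G$ is smooth and homogeneous of degree one, it fixes $CO$, and $G(M)e_1=Me_1$. For each point $y\in\Gamma$ at integer distance from the vertices, define a similarity near $y$ by
\[ T_y(x)=\Theta_1(y)+G(D\Theta_1(y))(x-y). \]
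At a vertex this does not depend on the edge, because $D\Theta_1(v)\in CO$.

Let $y$ and $y'$ be consecutive points. The linear parts of $T_y$ and $T_{y'}$ differ by at most $C\eta\omega/S$. Since $y'-y$ is parallel to $e_1$, Taylor's theorem gives the same bound for $|T_y(y')-T_{y'}(y')|$. Chaining these estimates, we get $|T_y-T_{y'}|\leq C\eta\omega/S$ on $B(y,10)$ whenever $y$ and $y'$ are at distance at most $20$.

Let $(\chi_y)$ be a partition of unity on $N_4$, subordinate to the balls $B(y,5)$, with first and second derivatives bounded by $C$. Set $\Phi=\sum_y\chi_yT_y$. On $B(y,5)$, the $C^2$ norm of $\Phi-T_y$ is at most $C\eta\omega/S$. So $\Phi$ is $(C\eta/S,C\eta/S)$-straight. We fix $S$ so large that $\Phi$ is $(\eta,\eta)$-straight. On the same ball, the $C^1$ norm of $T_y-\Theta_1$ is at most $C\eta\omega$. Hence
\[ |\Phi-\Theta|+|D\Phi-D\Theta|\leq C\eta S\omega. \]

\emph{Step 3: the diffeomorphism.} Let $\zeta$ be a smooth function that equals $1$ on $N_2$, is supported in the interior of $N_3$, and satisfies $0\leq\zeta\leq1$ and $|\nabla\zeta|\leq C$. Set $\Theta_2=\Theta+\zeta\cdot(\Phi-\Theta)$.

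For $x\in N_3$, the map $\Theta$ on $B(x,1)$ is within $C\eta\omega$, in the $C^1$ norm, of a similarity of ratio $\omega(x)$. So if $\eta S$ is small, there is a unique point $\sigma(x)\in B(x,\frac12)$ with $\Theta(\sigma(x))=\Theta_2(x)$. Extend $\sigma$ by the identity. It is smooth, and
\[ \dist(\sigma(x),x)+|D\sigma(x)-I|\leq C\eta S. \]
Choose $\eta$ so small that this is at most $\frac1{10}$, and set $\beta_0=\eta/S$. Then $\sigma$ is a local diffeomorphism of $N_4$ that is the identity near the boundary, and so it is a diffeomorphism. On $N_1$ we have $\Theta\circ\sigma=\Phi$, as required.
\end{proof}

\end{document}
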